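\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H_N}
\newcommand{\MM}{\mathbb M_N}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\II}{\mathcal I}
\newcommand{\e}{\epsilon}
\newcommand{\jx}{\langle X\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title[$\mathcal{PT}$-symmetric cubic matrix oscillators]
{The Bessis--Zinn-Justin conjecture for $\mathcal{PT}$-symmetric matrix oscillators}
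\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger operator $-\Delta+\tr(iX^3+BX^2+iCX)$ on the $N^2$-dimensional space of Hermitian $N\times N$ matrices $X$, where $B\geq0$ and $C$ are Hermitian matrices. We show that its whole spectrum is positive real whenever $C+\frac13B^2\geq 0$. In particular, the conjecture of Bessis and Zinn-Justin, which Shin proved in one variable, holds for matrices of every size and at every value of the coupling constant.

We also find the optimal constant in this condition. It does not depend on $N$, and it is the point where the $\mathcal{PT}$ symmetry of the one-dimensional potential $ix^3+i\gamma x$ first breaks. For $B>0$ we obtain a Weyl law for the eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{The main results}
Let $\HH$ be the space of Hermitian $N\times N$ matrices, with the Euclidean norm $|X|^2=\tr X^2$ and the corresponding Laplacian $\Delta$. This paper is about the eigenvalue problem
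\begin{equation}\label{problem}
Hu:=-\Delta u+\tr\left(iX^3+BX^2+iCX\right)u=\lambda u,\qquad u\in L^2(\HH).
\end{equation}
Throughout, $B,C\in\HH$ and $B\geq0$. These two matrices need not commute, and no invariance is imposed on $u$. The domain of $H$ consists of all $u\in L^2$ with $Hu\in L^2$. The operator is $\mathcal{PT}$-symmetric, in the sense that it commutes with $u(X)\mapsto\overline{u(-X)}$. We identify a scalar with the corresponding multiple of the identity matrix.

The following facts are standard. A proof is included in Section \ref{properties}.

\begin{proposition}\label{basic}
The operator $H$ has compact resolvent. Its spectrum consists of isolated eigenvalues of finite algebraic multiplicity, all with positive real part.
\end{proposition}

Our main result is that the eigenvalues are real.

\begin{theorem}\label{main}
Let $N\geq1$. If $C+\frac13B^2\geq0$, then every eigenvalue of \eqref{problem} is positive real.
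\end{theorem}

\begin{corollary}\label{bzj}
For all $N\geq1$, $\beta\geq0$ and $g\in\R\setminus\{0\}$, the spectrum of
$$-\Delta+\beta\tr X^2+ig\tr X^3$$
in $L^2(\HH)$ is positive real.
\end{corollary}
\begin{proof}
Replace $X$ by $g^{-1/5}X$, using the real fifth root. The operator becomes $g^{2/5}H$ with $B=\beta g^{-4/5}$ and $C=0$.
\end{proof}

\begin{remark}
For $N=2$, the corollary covers the potentials of H\'enon--Heiles type
$$\beta(x_0^2+|x|^2)+ig(x_0^3+3x_0|x|^2),\qquad (x_0,x)\in\R\times\R^3 .$$
For $B=\diag(b_1,\dots,b_N)$ and $C=0$, the potential in \eqref{problem} is that of Kontsevich's matrix model \cite{Kontsevich}. It describes $N^2$ coupled oscillators whose squared frequencies are proportional to the sums $b_j+b_k$.
\end{remark}

Theorem \ref{sharp} below replaces the hypothesis of Theorem \ref{main} by $C+\frac13B^2\geq\gamma_c$. Here $\gamma_c\approx-2.61$ is the threshold below which the one-dimensional potential $ix^3+i\gamma x$ first has non-real eigenvalues. This constant is optimal for every $N$. Theorem \ref{weyl} shows that for $B>0$ the number of eigenvalues up to $\Lambda$ is asymptotic to a positive multiple of $\Lambda^{5N^2/6}$.

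After a review of the background, we study in Section \ref{properties} a sequence of quartic problems that approximate \eqref{problem}. Theorem \ref{main} is proved in Section \ref{proof}, and its two extensions in Section \ref{extensions}. The last section lists questions that remain open.

\subsection{Motivation and earlier work}
Bessis and Zinn-Justin conjectured that the potential $igx^3+\beta x^2$ on the line has a positive real spectrum. The conjecture became widely known through the work of Bender and Boettcher \cite{BB1}. Dorey, Dunning and Tateo \cite{DDT} proved it for $\beta=0$. Shin \cite{Shin} proved it in general, and his result gives the case $N=1$ of Theorem \ref{main} after a translation. These proofs rest on Sibuya's subdominant solutions of an ordinary differential equation \cite{Sibuya}, as does the recent approach of Ramond \cite{Ramond}. They are therefore tied to one variable, and Shin's paper ends by asking what happens in higher dimensions.

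Much less is known there. Caliceti, Graffi and Sj\"ostrand \cite{CGS} proved reality for certain small bounded perturbations of self-adjoint operators. Coupled cubic oscillators have been studied by perturbation theory and numerically, beginning with \cite{BDMS}. The computations in \cite{Wang,BW} indicate that their levels can collide and leave the real axis. Thus a reality theorem at all couplings can be expected only for special cubic forms.

The $\mathcal{PT}$-symmetric matrix oscillators were introduced by Meisinger and Ogilvie, see \cite{OM}. When $B$ and $C$ are scalars, the eigenfunctions invariant under unitary conjugation are given by determinants of one-dimensional eigenfunctions. Their eigenvalues are sums of $N$ one-dimensional eigenvalues. This accounts for only $O(\Lambda^{5N/6})$ of the eigenvalues up to $\Lambda$. In the other symmetry sectors the eigenvalues of $X$ interact through inverse-square potentials, and for non-scalar $B$ or $C$ the conjugation symmetry itself is broken. To our knowledge, Theorem \ref{main} gives the first cubic oscillators that do not reduce to one dimension and whose whole spectrum is proved to be real at all couplings.

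The proof uses no spectral determinants, and for $N=1$ it is a new proof of Shin's theorem for the cubic. We approximate \eqref{problem} by a matrix version of the quasi-exactly solvable quartic of Bender and Boettcher \cite{BB2}. Its low-lying eigenfunctions turn out to be polynomials times an exponential, and they decay in three directions rather than two. The operator is therefore symmetric for a two-parameter family of contour integrals. The main point is that \emph{one of these complex integrals is positive definite on polynomials of the relevant degree}. This is a statement in one variable, and it passes to matrices through Weyl's integration formula.

Several ingredients are known in one variable. The degeneration of the quartic to the cubic is discussed in \cite{BB2,EG1}. The contour integrals of Section \ref{properties} are those of Bertola, Chavez-Heredia and Grava \cite{BCG}, who related their degeneracy to the quartic eigenfunctions. For quasi-exactly solvable quartic many-body operators, see \cite{Tanaka}. We also use a complex distortion of the kind familiar from the theory of resonances \cite{Hunziker}.

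\section{Properties of the solutions of a quartic problem}\label{properties}

\subsection{Positive contour integrals}
Fix an integer $J\geq2$ and put $n=J-1$. Let $\PP_k$ be the space of real polynomials in $t$ of degree at most $k$. For $a\in\R$ define
$$w_a(t)=\tfrac13t^3-at,\qquad \delta_ar=r'+2(t^2-a)r,$$
so that $(re^{2w_a})'=(\delta_ar)e^{2w_a}$. Let $\Gamma_\pm$ be the path from $-\infty$ to $0$ along the real axis, followed by the ray $\arg t=\pm\pi/3$. For $\zeta\in\C$ and a polynomial $f$, put
$$\ell_{a,\zeta}(f)=\zeta\int_{\Gamma_+}fe^{2w_a}\,dt+\overline\zeta\int_{\Gamma_-}fe^{2w_a}\,dt .$$
This functional is real on real polynomials, and
\begin{equation}\label{parts}
\ell_{a,\zeta}(\delta_ar)=0\quad\text{for every polynomial } r .
\end{equation}
Moreover,
\begin{equation}\label{bijection}
\zeta\mapsto\big(\ell_{a,\zeta}(1),\ell_{a,\zeta}(t)\big)\quad\text{is a bijection from $\C$ onto $\R^2$.}
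\end{equation}
Indeed, $y(a)=\ell_{a,\zeta}(1)$ satisfies $y'=-2\ell_{a,\zeta}(t)$ and $y''=4ay$, so it is enough to check \eqref{bijection} at $a=0$. There the two integrals over $\Gamma_+$ are positive multiples of $1+e^{i\pi/3}$ and $-1+e^{2i\pi/3}$. These numbers are independent over $\R$.

\begin{definition}
The pair $(a,\zeta)$ is \emph{positive} if $\ell_{a,\zeta}(p^2)>0$ for every nonzero $p\in\PP_n$. The number $a$ is \emph{admissible} if $(a,\zeta)$ is positive for some $\zeta$.
\end{definition}

\begin{lemma}\label{exist}
If $\delta_a\PP_{2n-2}$ contains no nonzero polynomial that is nonnegative on $\R$, then $a$ is admissible. This is the case for $a=3(J/4)^{2/3}$.
\end{lemma}
\begin{proof}
The nonnegative polynomials in $\PP_{2n}$ form a convex cone with a compact base. If the subspace $\delta_a\PP_{2n-2}$ misses this base, then some linear functional on $\PP_{2n}$ vanishes on the subspace and is strictly positive on the base. Since $\delta_a$ raises degrees by exactly two, such a functional is determined by its values at $1$ and $t$. By \eqref{parts} and \eqref{bijection} it is one of the $\ell_{a,\zeta}$.

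Now let $c=(J/4)^{1/3}$ and $a=3c^2$. Suppose that $\delta_ar\geq0$ for some nonzero $r\in\PP_{2n-2}$. Then $re^{2w_a}$ is strictly increasing and tends to $0$ at $-\infty$. Hence
\begin{equation}\label{logder}
r>0\quad\text{and}\quad r'/r\geq 2(a-t^2)\qquad\text{on }\R .
\end{equation}
Consider the positive measure
$$d\sigma=\frac1\pi\sqrt{\frac{t+3c}{c-t}}\,dt\qquad\text{on }[-3c,c].$$
The substitution $t=-c+2c\cos\theta$ turns it into $\frac{2c}{\pi}(1+\cos\theta)\,d\theta$ on $[0,\pi]$. This gives
$$\int2(a-t^2)\,d\sigma=8c^3=2J,\qquad \int\frac{d\sigma(t)}{t-z}=1-\sqrt{\frac{z+3c}{z-c}}\quad(z\notin\R),$$
with the principal square root. The second integral has real part at most $1$. Summing over the zeros $z$ of $r$, we obtain from \eqref{logder}
$$2J\leq\int\frac{r'}{r}\,d\sigma\leq\deg r\leq2J-4,$$
which is a contradiction.
\end{proof}

\begin{lemma}\label{monotone}
\textup{(i)} Let $\zeta\neq0$ and $\ell=\ell_{a,\zeta}$. Suppose that the form $\ell(pq)$ on $\PP_n$ is positive semidefinite but not definite. Then its null space is spanned by a polynomial $p$ of degree $n$, and $\ell(tp^2)<0$.

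\textup{(ii)} If $(a,\zeta)$ is positive, then so is $(a',\zeta)$ for every $a'\geq a$.
\end{lemma}
\begin{proof}
(i) Let $p$ be a nonzero null vector of least degree $k$. It is orthogonal to all of $\PP_n$. By \eqref{bijection} we have $k\geq1$, and so $\ell(p'^2)>0$. Since $t^2p'-ktp\in\PP_n$, equation \eqref{parts} with $r=pp'$ reduces to
$$\ell(p'^2)+2k\,\ell(tp^2)=0 .$$
Thus $\ell(tp^2)<0$. It follows that $tp\notin\PP_n$, so $k=n$. By the minimality of $k$, the null space is one-dimensional.

(ii) Otherwise there is a first $b>a$ at which positivity fails, and (i) provides a null vector $p$ for $\ell_{b,\zeta}$. The function $s\mapsto\ell_{s,\zeta}(p^2)$ is positive on $[a,b)$ and vanishes at $b$. But its derivative at $b$ is $-2\ell_{b,\zeta}(tp^2)>0$, which is impossible.
\end{proof}

\subsection{Polynomial solutions}
Let $\MM$ be the space of complex $N\times N$ matrices $T$. For $E\in\MM$, let $\partial_E$ be the holomorphic derivative in the direction $E$. If $E$ depends on $T$, then $\partial_E$ denotes the corresponding vector field. Fix an orthonormal basis $(E_\alpha)$ of $\HH$, and put $\Delta_T=\sum_\alpha\partial_{E_\alpha}^2$.

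Assume that $M:=J-N\geq0$. For $A\in\HH$ define
$$W(T)=\tr\left(\tfrac13T^3-AT\right),\qquad \LL=\Delta_T+2\partial_{T^2-A}-2M\tr T .$$
We have $\partial_EW=\tr(E(T^2-A))$. Since $\sum_\alpha E_\alpha^2=N$, we also have $\Delta_TW=2N\tr T$. Therefore
\begin{equation}\label{gauge}
e^W\LL e^{-W}=\Delta_T-\tr(T^2-A)^2-2J\tr T .
\end{equation}
The right-hand side is the matrix version of the quartic of \cite{BB2}.

\begin{proposition}\label{poly}
Suppose that the least eigenvalue of $A$ is admissible. Let $\phi\neq0$ be a polynomial on $\MM$ such that $\LL\phi=\mu\phi$ and
\begin{equation}\label{rankone}
\partial_E^{M+1}\phi=0\quad\text{for every $E\in\MM$ of rank one.}
\end{equation}
Then $\mu$ is real.
\end{proposition}
\begin{proof}
For a unitary matrix $U$ and $t\in\C^N$, write
$$T_U(t)=U\diag(t)U^*,\qquad a_j(U)=(U^*AU)_{jj},\qquad v(t)=\prod_{j<k}(t_j-t_k).$$
Then $W(T_U(t))=\sum_jw_{a_j(U)}(t_j)$. No $a_j(U)$ is smaller than the least eigenvalue of $A$. So by Lemma \ref{monotone}(ii) there is a single $\zeta$ for which all the pairs $(a_j(U),\zeta)$ are positive. Let
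$$\ell_U=\ell_{a_1(U),\zeta}\otimes\dots\otimes\ell_{a_N(U),\zeta},$$
a functional on polynomials in $t_1,\dots,t_N$. For a polynomial $F$ on $\MM$ put
$$\II(F)=\int\ell_U\big(v^2\,F\circ T_U\big)\,dU,$$
where $dU$ is Haar measure.

First we show that $\LL$ is symmetric with respect to $\II$. For an entire function $G$ on $\MM$ and $E\in\HH$, we claim that
\begin{equation}\label{divergence}
v^2\int(\partial_EG)\circ T_U\,dU=\sum_{j=1}^N\frac{\partial}{\partial t_j}\left(v^2\int(U^*EU)_{jj}\,G\circ T_U\,dU\right).
\end{equation}
Both sides are entire in $t$, so it is enough to prove this in the real chamber $t_1<\dots<t_N$. Take a test function $f$ in the chamber, and regard it as a function on $\HH$ through the ordered eigenvalues. First order perturbation theory gives $\partial_Ef=\sum_j(U^*EU)_{jj}\,\partial f/\partial t_j$. By Weyl's integration formula, Lebesgue measure on $\HH$ is a constant multiple of $v^2\,dt\,dU$. Hence the identity $\int_{\HH}f\,\partial_EG=-\int_{\HH}G\,\partial_Ef$ is \eqref{divergence} tested against $f$. This proves the claim.

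Take $G=Fe^{2W}$ and integrate \eqref{divergence} over $\zeta\Gamma_++\overline\zeta\Gamma_-$ in each variable. The right-hand side contributes zero, so $\II(\partial_EF+2F\partial_EW)=0$. Apply this with $E=E_\alpha$ and $F=\psi\,\partial_{E_\alpha}\chi$, where $\psi$ and $\chi$ are polynomials, and sum over $\alpha$. We get
\begin{equation}\label{symmetric}
\II(\psi\LL\chi)=-\sum_\alpha\II(\partial_{E_\alpha}\psi\,\partial_{E_\alpha}\chi)-2M\,\II(\psi\chi\tr T)=\II(\chi\LL\psi).
\end{equation}
The polynomial $\phi^\#(T)=\overline{\phi(T^*)}$ satisfies $\LL\phi^\#=\overline\mu\phi^\#$, because $A$ is Hermitian. Thus $(\mu-\overline\mu)\,\II(\phi\phi^\#)=0$.

It remains to show that $\II(\phi\phi^\#)>0$. Put $P_U=v\cdot\phi\circ T_U$. Then
$$\II(\phi\phi^\#)=\int\ell_U\Big(P_U(t)\,\overline{P_U(\overline t)}\Big)\,dU .$$
The matrix $\partial T_U/\partial t_j$ has rank one. So by \eqref{rankone}, the degree of $P_U$ in each variable is at most $M+(N-1)=n$. On such polynomials, the form in the integrand is a tensor product of $N$ positive definite Hermitian forms, and so it is positive definite. Finally, $P_U\neq0$ on a nonempty open set of $U$, since $\phi$ does not vanish identically on $\HH$.
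\end{proof}

\subsection{The approximating operators}
From now on $J$ tends to infinity through a sequence of integers, and
$$\e=(16J)^{-1/5}.$$
Let $C_\e\in\HH$ be any matrices with $C_\e\to C$, and put $D_\e=C_\e+\frac13B^2$. The letter $K$ denotes positive constants that do not depend on small $\e$.

The quartic term requires a bent contour. Define
$$h(x)=h_\e(x)=\frac{\sqrt{1+\e^2x^2}-1}{2\e},\qquad Z=iX+h(X),\qquad Y=Z+\tfrac13B,$$
where $X\in\HH$. Note that $0\leq h(x)\leq|x|/2$. The derivatives of the matrix function $h(X)$ are given by divided differences of $h$. In particular its first derivative $S(X)$ is a symmetric operator on $\HH$ of norm at most $\frac12$, and its derivatives of order $k\geq2$ are $O(\e^{k-1})$ uniformly in $X$.

For $E\in\MM$, let $\partial^Z_E$ be the complex vector field $(i+S(X))^{-1}E$ on $\HH$. Then $\partial_E^ZZ=E$, so these fields act on holomorphic functions of $Z$ as the usual derivatives. They commute, because their commutators annihilate all entries of $Z$. Put $\Delta_Z=\sum_\alpha(\partial^Z_{E_\alpha})^2$ and
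\begin{equation}\label{Heps}
H_\e=\Delta_Z+V_\e,\qquad V_\e=-\tr\left(Z^3+BZ^2-C_\e Z\right)-\e^2\tr\left(Y^2-D_\e\right)^2 .
\end{equation}
We consider $H_\e$ on its maximal domain in $L^2(\HH)$. We also allow $\e=0$, with $h=0$ and $C_0=C$. Then $H_0=H$. As $\e\to0$, the coefficients of $H_\e$ and all their derivatives converge locally uniformly to those of $H$.

For $\e>0$ introduce
\begin{equation}\label{scaling}
T=\e^{1/3}\left(Y+\frac1{4\e^2}\right),\qquad A=A_\e=3(J/4)^{2/3}+\e^{2/3}D_\e ,
\end{equation}
and interpret $\partial_E$ as $\e^{-1/3}\partial_E^Z$. Since $3(J/4)^{2/3}=\frac3{16}\e^{-10/3}$, we have
$$T^2-A=\e^{2/3}\left(Y^2-D_\e+\frac{Y}{2\e^2}-\frac1{8\e^4}\right).$$
Up to real additive constants, therefore,
\begin{align*}
\e^{2/3}\tr(T^2-A)^2&=\e^2\tr(Y^2-D_\e)^2+\tr(Y^3-D_\e Y)-\frac{\tr Y}{8\e^4},\\
2J\e^{2/3}\tr T&=\frac{\tr Y}{8\e^4},\\
\tr(Y^3-D_\e Y)&=\tr(Z^3+BZ^2-C_\e Z).
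\end{align*}
Comparison with \eqref{gauge} shows that
\begin{equation}\label{conjugate}
H_\e=\e^{2/3}e^W\LL e^{-W}+\kappa_\e\quad\text{for some }\kappa_\e\in\R .
\end{equation}

We need estimates that are uniform in $\e$. Write $\jx=(1+|X|^2)^{1/2}$ and
$$\Theta=\tr\big(h(X)X^2\big)+\e^2|X|^4\geq0 .$$

\begin{lemma}\label{estimates}
For all small $\e\geq0$, the operator $H_\e$ has compact resolvent and $C_c^\infty$ is a core for it. On its domain,
\begin{align}
\Re\langle H_\e u,u\rangle&\geq\tfrac13\|\nabla u\|^2+K^{-1}\|\Theta^{1/2}u\|^2-K\|u\|^2,\label{accretive}\\
\|\nabla u\|^2+\|\jx^{1/4}u\|^2&\leq K\left(\|H_\e u\|^2+\|u\|^2\right).\label{compact}
\end{align}
For $\e>0$ its eigenfunctions are Schwartz functions.
\end{lemma}
\begin{proof}
We have
$$\Delta_Z=-\operatorname{div}\big((1-iS)^{-2}\nabla\big)+b\cdot\nabla,$$
where $b=O(\e)$ and all coefficients have bounded derivatives. The Hermitian part of $(1-iS)^{-2}$ is $(1-S^2)(1+S^2)^{-2}\geq\frac{12}{25}$.

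Next we estimate the potential. For $x\in\R$ and $z=ix+h(x)$,
$$-\Re z^2\geq0,\qquad-\Re z^3\geq\tfrac{11}4hx^2,\qquad-\e^2\Re z^4\geq\tfrac14\e^2x^4-K\e hx^2 .$$
The first two inequalities follow from $0\leq h\leq|x|/2$. By scaling, it is enough to check the third for $\e=1$. It holds for large $|x|$ because $-\Re z^4/x^4\to\frac7{16}$, and on bounded intervals because there $|z|^4\leq 2x^4\leq Khx^2$.

We apply these inequalities to the eigenvalues of $X$. The term $-\tr BZ^2$ has nonnegative real part, since $B\geq0$. The remaining terms in $\Re V_\e$ are $\tr C_\e h(X)$ and a term of size $O(\e^2\jx^3)$. Both are bounded by an arbitrarily small multiple of $\Theta$ plus a constant. For the imaginary part we use $-\Im z^3=x^3-3h^2x$ and $-\Im z^2=-2hx$. The result is
\begin{equation}\label{potential}
\Re V_\e\geq K^{-1}\Theta-K,\qquad\left|\Im V_\e-\tr X^3\right|\leq K(\jx+\Theta).
\end{equation}
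This proves \eqref{accretive} for $u\in C_c^\infty$.

Put $\chi=\jx^{-3}\tr X^3$ and $g=\jx^{-3/2}\tr X^3$. The functions $\chi$ and $\nabla\chi$ are bounded, and \eqref{potential} gives $\chi\,\Im V_\e\geq\frac12g^2-K(1+\Theta)$. Take the imaginary part of $\langle H_\e u,\chi u\rangle$ and use \eqref{accretive}. It follows that $\|gu\|^2$, like $\|\nabla u\|^2$, is bounded by the right-hand side of \eqref{compact}. The derivative $\dot g$ of $g$ in the direction of the identity matrix satisfies
$$\dot g\geq3\jx^{1/2}-K(1+|g|),\qquad\int\dot g\,|u|^2\leq2\sqrt N\,\|gu\|\,\|\nabla u\|,$$
where the second inequality is an integration by parts. This proves \eqref{compact} for $u\in C_c^\infty$.

Now suppose only that $u,H_\e u\in L^2$. By elliptic regularity, the second derivatives of $u$ are locally square integrable. Let $f_R(X)=f(X/R)$, where $f\in C_c^\infty$ is real and equals $1$ near $0$. Taking the real part of $\langle H_\e u,f_R^2u\rangle$ shows that $\|f_R\nabla u\|$ stays bounded as $R\to\infty$. Hence $\nabla u\in L^2$, and $f_Ru\to u$ in the graph norm. So $C_c^\infty$ is a core, and both estimates extend to the domain. The same argument applies to the formal adjoint, which has the same form. Therefore $H_\e+s$ is invertible for large $s$. Its inverse is compact by \eqref{compact} and Rellich's theorem.

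Finally let $\e>0$, so that $\Re V_\e\to+\infty$ at infinity. If $H_\e u=\lambda u$, we test the equation against $\omega^2u$, where $\omega=\exp\min(\jx,R)$. This gives
$$\int(\Re V_\e-\Re\lambda-K)\,\omega^2|u|^2\leq0 .$$
Letting $R\to\infty$, we find that $e^{\jx}u\in L^2$. All derivatives of $V_\e$ grow at most polynomially. Interior elliptic estimates on unit balls now show that $u$ is a Schwartz function.
\end{proof}

\begin{proof}[Proof of Proposition \ref{basic}]
Take $\e=0$ in Lemma \ref{estimates}. Since $B\geq0$, we have $\Re\langle Hu,u\rangle\geq\|\nabla u\|^2$ on the core, and hence on the whole domain.
\end{proof}

The next lemma shows that the polynomial solutions account for all the spectrum that survives as $\e\to0$. Its proof uses an intertwining operator of Bernstein--Gelfand--Gelfand type, which for $N=1$ is $d^J/dt^J$.

\begin{lemma}\label{gap}
Let $\e>0$ be small, and let $u$ be an eigenfunction of $H_\e$ whose eigenvalue satisfies $\Re\lambda<\e^{-1}-K$, with $K$ as in \eqref{accretive}. Then $u=e^{W(T)}\phi(T)$, where $\phi$ is a polynomial that satisfies \eqref{rankone} and
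$$\LL\phi=\mu\phi,\qquad\lambda=\e^{2/3}\mu+\kappa_\e .$$
\end{lemma}
\begin{proof}
By \eqref{conjugate}, the smooth function $\phi=e^{-W}u$ satisfies $\LL\phi=\mu\phi$. Let $E=\xi\eta^{\mathsf t}$ with $\xi,\eta\in\C^N$. Then $\partial_ET^2=TE+ET$ and $\partial_E^2T^2=2(\tr E)E$. Leibniz's rule gives
$$\partial_E^k\LL=\LL\partial_E^k+2k\,\partial_{TE+ET}\,\partial_E^{k-1}+2k(k-1-M)(\tr E)\,\partial_E^{k-1}.$$
We choose $k=M+1$, so that the last term vanishes.

Regard $\Phi=\partial_{\xi\eta^{\mathsf t}}^k\phi$ as a function of $X$ with values in the finite-dimensional space of polynomials in $(\xi,\eta)$ that are homogeneous of degree $k$ in each of $\xi$ and $\eta$. On this space define
$$\rho(T)=(T\xi)\cdot\nabla_\xi+(T^{\mathsf t}\eta)\cdot\nabla_\eta .$$
The identity above says that $(\LL+2\rho(T))\Phi=\mu\Phi$. Hence $\Psi=e^W\Phi$ solves
\begin{equation}\label{shifted}
H_\e\Psi+2\e^{2/3}\rho(T)\Psi=\lambda\Psi .
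\end{equation}
The components of $\Psi$ are combinations of derivatives of $u$ with smooth coefficients of polynomial growth. By Lemma \ref{estimates} they are Schwartz functions.

Give the polynomials in $(\xi,\eta)$ the Fock inner product, in which differentiation in a variable is adjoint to multiplication by it. Then $\rho(T)^*=\rho(T^*)$ and $\rho(1)=2k$, and $\rho$ maps nonnegative matrices to nonnegative operators. By \eqref{scaling},
$$\tfrac12(T+T^*)=\e^{1/3}\left(h(X)+\tfrac13B+\frac1{4\e^2}\right)\geq\tfrac14\e^{-5/3}.$$
So the Hermitian part of $2\e^{2/3}\rho(T)$ is at least $k/\e$. Pairing \eqref{shifted} with $\Psi$ and using \eqref{accretive}, we get
$$(\Re\lambda+K-k/\e)\,\|\Psi\|^2\geq0 .$$
Therefore $\Psi=0$, which is \eqref{rankone}.

The matrix units have rank one and form a basis of $\MM$. So all derivatives of $\phi$ of order greater than $N^2M$ vanish. A function annihilated by every $\partial_E$ is constant, and it follows by induction on the order that $\phi$ is a polynomial in $T$. A polynomial that vanishes on our contour is zero, since all its derivatives vanish there too. Thus \eqref{rankone} and $\LL\phi=\mu\phi$ hold on all of $\MM$.
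\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
We first show that no eigenvalue of $H$ is lost in the approximation.

\begin{lemma}\label{limit}
\textup{(i)} Suppose that $\|u_\e\|=1$, $\lambda_\e\to\lambda$ and $(H_\e-\lambda_\e)u_\e\to0$ along a sequence $\e\to0$. Then a subsequence of $u_\e$ converges in $L^2$ to an eigenfunction of $H$ with eigenvalue $\lambda$.

\textup{(ii)} If $\lambda$ is an eigenvalue of $H$, then its distance to the spectrum of $H_\e$ tends to $0$.
\end{lemma}
\begin{proof}
(i) By \eqref{compact}, a subsequence converges in $L^2$ to some $u$ of norm one. The convergence of the coefficients gives $Hu=\lambda u$ in the sense of distributions.

(ii) Otherwise there is a closed disk centered at $\lambda$ that misses the spectrum of $H_\e$ along a sequence $\e\to0$. By Proposition \ref{basic} we may assume that its boundary contains no eigenvalue of $H$. Then (i) shows that $\|(H_\e-z)^{-1}\|$ is bounded on the boundary, uniformly for small $\e$ in the sequence. By the maximum principle the same bound holds at $z=\lambda$. So $\|u\|\leq K\|(H_\e-\lambda)u\|$ for $u\in C_c^\infty$. In the limit we get $\|u\|\leq K\|(H-\lambda)u\|$ on a core for $H$, which is a contradiction.
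\end{proof}

\begin{proposition}\label{criterion}
Suppose that $C_\e\to C$ can be chosen so that the least eigenvalue of $A_\e$ is admissible for all large $J$. Then every eigenvalue of $H$ is positive real.
\end{proposition}
\begin{proof}
By Lemma \ref{limit}(ii), an eigenvalue $\lambda$ of $H$ is a limit of eigenvalues $\lambda_\e$ of $H_\e$. For small $\e$ we have $\Re\lambda_\e<\e^{-1}-K$. By Lemma \ref{gap} and Proposition \ref{poly}, such a $\lambda_\e$ is real. Hence $\lambda$ is real, and it is positive by Proposition \ref{basic}.
\end{proof}

Now suppose that $C+\frac13B^2\geq0$, and take $C_\e=C$. Then $A_\e\geq3(J/4)^{2/3}$ by \eqref{scaling}. Its least eigenvalue is admissible by Lemmas \ref{exist} and \ref{monotone}(ii). So Proposition \ref{criterion} applies, and Theorem \ref{main} is proved. \qed

\begin{remark}
The hypothesis is independent of $N$ because of an exact balance of degrees. The polynomial solutions have degree at most $J-N$ in each eigenvalue of $T$, and the Vandermonde determinant adds $N-1$. The total is $J-1$ for every $N$.
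\end{remark}

\section{Extensions of Theorem \ref{main}}\label{extensions}

\subsection{The optimal constant}
Let $L_\gamma=-d^2/dx^2+ix^3+i\gamma x$ in $L^2(\R)$, and define
$$\gamma_c=\inf\{\gamma\in\R:\ \text{the spectrum of $L_{\gamma'}$ is real for all $\gamma'\geq\gamma$}\}.$$
Theorem \ref{main} gives $\gamma_c\leq0$. It is known that $\gamma_c$ is finite \cite{DT,EG3}, and numerically $\gamma_c\approx-2.61$ \cite{Handy}. We do not use the numerical value.

\begin{theorem}\label{sharp}
Let $N\geq1$.

\textup{(i)} If $C+\frac13B^2\geq\gamma_c$, then every eigenvalue of \eqref{problem} is positive real.

\textup{(ii)} There are $\gamma<\gamma_c$, arbitrarily close to $\gamma_c$, for which \eqref{problem} with $B=0$ and $C=\gamma$ has a non-real eigenvalue.
\end{theorem}

We use two results of Sibuya \cite{Sibuya}, both recalled in \cite{Shin}. First, $L_\gamma$ has infinitely many eigenvalues. Second, the equation $f''=(ix^3+i\gamma x-\lambda)f$ has nonzero solutions $f_\pm$, entire in $(x,\gamma,\lambda)$, that decay faster than any exponential as $x\to\pm\infty$, locally uniformly in $(\gamma,\lambda)$.

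The next lemma follows from the smoothness of the spectral locus, which is known (see \cite{EG3}). We include a direct proof.

\begin{lemma}\label{nonzero}
If $d>\gamma_c$ and $u$ is an eigenfunction of $L_d$, then $\int_\R u^2\,dx\neq0$.
\end{lemma}
\begin{proof}
Let $\lambda_0\in\R$ be the eigenvalue. Put $q=ix^3+idx-\lambda_0$ and $m_j=\int x^ju^2\,dx$. The function $y=u^2$ satisfies $y'''=4qy'+2q'y$. Multiplying by $x^j$ and integrating expresses $(4j+6)m_{j+2}$ as a combination of lower moments. If $m_0=m_1=0$, then all moments vanish. This is impossible, because the Fourier transform of $y$ is entire and nonzero.

The eigenvalues of $L_\gamma$ are the zeros of the Wronskian $F(\gamma,\lambda)=f_-f_+'-f_-'f_+$. At $(d,\lambda_0)$ we have $f_-f_+=cu^2$ with $c\neq0$, and Green's identity gives $\partial_\lambda F=cm_0$ and $\partial_\gamma F=-icm_1$. Suppose that $m_0=0$. Then $m_1\neq0$. Since the eigenvalues of $L_d$ are isolated, the zero set of $F$ is locally a curve
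$$\gamma-d=\alpha(\lambda-\lambda_0)^k+\cdots,\qquad\alpha\neq0,\quad k\geq2 .$$
The $k$ solutions $\lambda$ cannot all be real for real $\gamma$ on both sides of $d$. This contradicts $d>\gamma_c$.
\end{proof}

The set of admissible numbers is open. It lies in $(0,\infty)$, because $\ell_{a,\zeta}(t^2)=a\,\ell_{a,\zeta}(1)$. By Lemmas \ref{exist} and \ref{monotone} it is an interval $(a_J^*,\infty)$ with $a_J^*<3(J/4)^{2/3}$. We now describe its endpoint. Related facts about multiple eigenvalues and real zeros for the quartic appear in \cite{BCG,EG2}.

\begin{lemma}\label{endpoint}
Let $N=1$ and $A=a=a_J^*$. Then the eigenvalues of $\LL$ on $\PP_n$ are real. The least of them has an eigenvector $p$ such that $p^2=\delta_ar$ for some $r\in\PP_{2n-2}$.
\end{lemma}
\begin{proof}
Here $\LL p=p''+2(t^2-a)p'-2ntp$, so $\LL$ preserves $\PP_n$. Its eigenvalues are real for $a>a_J^*$ by Proposition \ref{poly}, and for $a=a_J^*$ by continuity.

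Take a limit of positive pairs with $|\zeta|=1$. We obtain $\ell=\ell_{a,\zeta}$ whose form on $\PP_n$ is positive semidefinite but not definite. Let $p$ span its null space, as in Lemma \ref{monotone}(i). By \eqref{symmetric}, $\LL$ preserves the null space, so $\LL p=\mu p$ for some $\mu$. By Lemma \ref{exist}, there is a nonzero $r\in\PP_{2n-2}$ with $\delta_ar\geq0$. Write $\delta_ar$ as a sum of two squares. Since $\ell(\delta_ar)=0$, both are squares of null vectors. After rescaling $r$ we have $\delta_ar=p^2$.

The polynomial $p$ has $n$ distinct real zeros $t_1<\dots<t_n$. Otherwise $p=((t-\alpha)^2+\beta^2)p_1$ with $\alpha,\beta\in\R$, and
$$0=\ell(pp_1)=\ell\big((t-\alpha)^2p_1^2\big)+\beta^2\ell(p_1^2)>0 .$$

Suppose that $\LL q=\mu'q$ for some nonzero $q\in\PP_n$ and $\mu'<\mu$. The function $e^{2w_a}(p'q-pq')$ vanishes at $-\infty$ and has derivative $(\mu-\mu')e^{2w_a}pq$. By Sturm's comparison argument, $q$ has a zero in each of the intervals $(-\infty,t_1),(t_1,t_2),\dots,(t_{n-1},t_n)$. These $n$ zeros $s_j$ are simple, and $q''=-2(t^2-a)q'$ at each of them. Since $\deg r\leq2n-2$, the residues of $r/q^2$ add up to zero. But their sum is
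$$\sum_j\frac{r'(s_j)-r(s_j)q''(s_j)/q'(s_j)}{q'(s_j)^2}=\sum_j\frac{(\delta_ar)(s_j)}{q'(s_j)^2}=\sum_j\frac{p(s_j)^2}{q'(s_j)^2}>0 .$$
This contradiction shows that $\mu$ is the least eigenvalue.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) Define $d_J<0$ by $a_J^*=3(J/4)^{2/3}+\e^{2/3}d_J$. We claim that
\begin{equation}\label{limsup}
\limsup_{J\to\infty}d_J\leq\gamma_c .
\end{equation}
Suppose instead that $d_J\to d>\gamma_c$ along a subsequence. Consider the operators \eqref{Heps} with $N=1$, $B=0$ and $C_\e=d_J$. They approximate $L_d$, and $A_\e=a_J^*$.

Take $p$ and $\mu$ from Lemma \ref{endpoint}. The two ends of the contour $x\mapsto T(x)$ have the directions $\frac12\pm i$, along which $e^W$ decays. So a constant multiple $u_\e$ of $pe^W$ is a normalized eigenfunction of $H_\e$, with real eigenvalue $\lambda_\e=\e^{2/3}\mu+\kappa_\e$. Since $p^2e^{2W}=(re^{2W})'$, we have
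\begin{equation}\label{isotropic}
\int_\R u_\e(x)^2\,(i+h_\e'(x))\,dx=0 .
\end{equation}

The numbers $\lambda_\e$ are bounded below by \eqref{accretive}. They are also bounded above. Indeed, by Lemma \ref{limit}(ii) some eigenvalues of $H_\e$ converge to an eigenvalue of $L_d$. By Lemma \ref{gap} they come from eigenvalues of $\LL$ on $\PP_n$, and so they are not smaller than $\lambda_\e$. By Lemma \ref{limit}(i), a subsequence of $u_\e$ now converges in $L^2$ to an eigenfunction $u$ of $L_d$. Since $h_\e'\to0$ boundedly, \eqref{isotropic} gives $\int u^2\,dx=0$. This contradicts Lemma \ref{nonzero} and proves \eqref{limsup}.

Return to general $N$, $B$ and $C$. Let $d_0\geq\gamma_c$ be the least eigenvalue of $C+\frac13B^2$, and put
$$C_\e=C+\max(d_J-d_0,0)+J^{-1}.$$
Then $C_\e\to C$ by \eqref{limsup}, and the least eigenvalue of $A_\e$ exceeds $a_J^*$. So Proposition \ref{criterion} applies.

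(ii) By (i) and the definition of $\gamma_c$, there are $\gamma<\gamma_c$ arbitrarily close to $\gamma_c$ for which $L_\gamma$ has a non-real eigenvalue $\lambda_1$. Then $\overline{\lambda_1}$ is also an eigenvalue. Choose distinct eigenvalues $\lambda_2,\dots,\lambda_N$ different from these two. Replacing $\lambda_1$ by $\overline{\lambda_1}$ if necessary, we may assume that $\lambda=\sum_k\lambda_k$ is not real.

Let $u_k$ be the corresponding eigenfunctions, and let $x_1,\dots,x_N$ be the eigenvalues of $X$. The function $u=\det(u_k(x_j))/v(x)$ is symmetric and entire in $x$, and hence smooth on $\HH$. It is nonzero, and it lies in $L^2(\HH)$ by Weyl's formula. On functions of the eigenvalues, $\Delta$ acts as $v^{-1}\sum_j\partial_{x_j}^2\,v$. Hence $Hu=\lambda u$.
\end{proof}

\subsection{The number of eigenvalues}
A non-self-adjoint operator with compact resolvent may have few eigenvalues, or none. Once reality is known, we can count the eigenvalues of $H$ by a Tauberian argument.

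\begin{theorem}\label{weyl}
Suppose that $B>0$ and $C+\frac13B^2\geq\gamma_c$. Then the number of eigenvalues of \eqref{problem} in $(0,\Lambda]$, counted with algebraic multiplicity, is
$$\frac{\mathcal A_N+o(1)}{(4\pi)^{N^2/2}\,\Gamma(1+5N^2/6)}\;\Lambda^{5N^2/6}\qquad\text{as }\Lambda\to\infty,$$
where
$$\mathcal A_N=\int_{\HH}\exp\left(-i\tr(X-i)^3\right)dX>0 .$$
\end{theorem}

For $N=1$ we have $\mathcal A_1=\sqrt3\,\Gamma(4/3)$, in agreement with the eigenvalue asymptotics in \cite{Shin}.

\begin{proof}
Let $V$ be the potential in \eqref{problem}. By the Feynman--Kac formula, the kernel of $e^{-tH}$ is dominated by the heat kernel of the harmonic oscillator $-\Delta+\tr BX^2$. So $e^{-tH/2}$ is Hilbert--Schmidt and $e^{-tH}$ is of trace class. By Lidskii's theorem,
$$\sum_je^{-t\lambda_j}=(4\pi t)^{-N^2/2}\,\mathbb E\int_{\HH}\exp\left(-\int_0^tV(X+\omega_s)\,ds\right)dX,$$
where $\omega$ is a Brownian bridge in $\HH$ of duration $t$. By translating $X$, we may replace $\omega$ by $\omega-t^{-1}\int_0^t\omega_s\,ds$. Then
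$$\int_0^tV(X+\omega_s)\,ds=tV(X)+3i\tr(X\Omega)+\int_0^t\tr(i\omega_s^3+B\omega_s^2)\,ds,$$
where $\Omega=\int_0^t\omega_s^2\,ds\geq0$. We realize $\omega$ by scaling a fixed bridge of duration one. Then $\Omega=O(t^2)$ for each path. The last integral has nonnegative real part and tends to $0$ with $t$.

Replace $X$ by $t^{-1/3}X$. The remaining integral over $X$ becomes
$$t^{-N^2/3}\int_{\HH}\exp\left(-\tr(iX^3+B'X^2+iC'X)\right)dX,$$
with $B'=t^{1/3}B$ and $C'=t^{2/3}C+3t^{-1/3}\Omega$. By Cauchy's theorem we may replace $X$ by $X-i$. The integrand then has modulus at most $\exp(-3|X|^2+N+\tr B'-\tr C')$. Since $\Omega\geq0$, this is at most $Ke^{-3|X|^2}$ for $t\leq1$. Dominated convergence gives
$$\sum_je^{-t\lambda_j}=(4\pi)^{-N^2/2}\,(\mathcal A_N+o(1))\,t^{-5N^2/6}\qquad\text{as }t\to0 .$$
All $\lambda_j$ are positive by Theorem \ref{sharp}. So $\mathcal A_N\geq0$, and the result follows from Karamata's theorem once we know that $\mathcal A_N\neq0$.

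By Weyl's formula, $\mathcal A_N$ is a nonzero multiple of the Hankel determinant $\det(\Ai^{(j+k)}(0))_{0\leq j,k<N}$. Suppose that it vanishes. Then a nontrivial linear combination $y$ of $\Ai,\dots,\Ai^{(N-1)}$ vanishes to order at least $N$ at $0$. Put $l=\lfloor N/2\rfloor$. Airy's equation gives $y=P\Ai+R\Ai'$, with real polynomials such that $\deg P<N-l$ and $\deg R<l$.

Let $-\alpha_k<0$ be the zeros of $\Ai$. By Hadamard's factorization, $\Ai'/\Ai$ differs by a constant from $\sum_k\left((x+\alpha_k)^{-1}-\alpha_k^{-1}\right)$. Comparing the coefficients of $x^j$ in $y/\Ai$, we find
$$\sum_kR(-\alpha_k)\,\alpha_k^{-j-1}=0\qquad\text{for }N-l\leq j\leq N-1 .$$
A linear combination of these equations is $\sum_kR(-\alpha_k)^2\alpha_k^{-N}=0$. Hence $R=0$, then $P=0$, and so $y=0$. But $\Ai$ has order $\frac32$, so it satisfies no linear equation with constant coefficients. This contradiction completes the proof.
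\end{proof}

\section{Conclusions}
The reality of the spectrum of the imaginary cubic oscillator is not confined to one dimension. It holds for the operator \eqref{problem} in $N^2$ variables, at all couplings and with matrix coefficients, down to the same threshold $\gamma_c$ as for $N=1$. The mechanism is that all eigenvalues are limits of eigenvalues of finite matrices, which are self-adjoint for an inner product given by a contour integral.

We have passed to the limit only in the eigenvalues, and not in the inner products. In particular, we have not shown that the root vectors of $H$ are complete in $L^2(\HH)$ for general $N$, nor that $H$ has no Jordan blocks when $C+\frac13B^2>\gamma_c$. Uniform control of the functionals $\II$ as $J\to\infty$ would be a natural way to approach both questions.

Our argument also uses that the Jacobian $v^2$ in Weyl's formula is the square of a polynomial. For real symmetric matrices the Jacobian is $|v|$, and we do not know whether the analogue of Theorem \ref{main} holds. The same question arises for $N$ cubic oscillators with an inverse-square interaction of arbitrary strength.

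\end{document}
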